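\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\LL}{[t^{\pm1}]}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Orth}{O}
\DeclareMathOperator{\Mat}{Mat}

\title[Hermitian forms and the unknotting of surfaces]{Hermitian forms over $\ZZ[t,t^{-1}]$ and the unknotting of surfaces in 4-manifolds}
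\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We prove that every nonsingular indefinite hermitian form over $\ZZ[t,t^{-1}]$ is extended from the integers, and deduce that a locally flat closed orientable surface in $S^4$ with knot group $\ZZ$ is topologically unknotted, whatever its genus. This removes the stable range hypotheses from theorems of Hambleton--Teichner and Conway--Powell.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Lambda=\ZZ\LL$, with the involution $\bar t=t^{-1}$. Three definitions are needed to state our results.

\subsection*{Hermitian forms}
Let $A$ be a commutative ring. A \emph{hermitian form} over $A\LL$ is a free module $M$ of finite rank with a pairing $\langle-,-\rangle$ that is linear in the first variable and satisfies $\langle y,x\rangle=\overline{\langle x,y\rangle}$. It is \emph{nonsingular} if its Gram matrix is invertible. Its \emph{reduction} is the symmetric bilinear form over $A$ given by
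\[
  M(1)\coloneqq M/(t-1)M.
\]
A form over $\Lambda$ is called \emph{definite} or \emph{indefinite} according to its reduction.

\subsection*{Extended forms}
A symmetric bilinear form $Q$ over $A$ gives a hermitian form $Q\LL$ with the same Gram matrix. We say $M$ is \emph{extended} if it is isometric to such a form. Setting $t=1$ shows that in this case
\[
  M\cong M(1)\LL.
\]

\subsection*{$\ZZ$-surfaces}
All manifolds are topological, connected and oriented. Let $X$ be a closed simply connected 4-manifold. A \emph{$\ZZ$-surface} is a closed locally flat surface $\Sigma\subset X$ with $\pi_1(X\smallsetminus\Sigma)\cong\ZZ$. Two surfaces are \emph{equivalent} if an orientation-preserving homeomorphism of $X$ takes one to the other. A surface is \emph{unknotted} if it is equivalent to the boundary of a standard handlebody in a 4-ball.

\medskip

Our main theorem is the following.

\begin{maintheorem}\label{main}
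  Every nonsingular indefinite hermitian form over $\Lambda$ is extended.
\end{maintheorem}

Hambleton and Teichner \cite{HT97} proved this when the rank $r$ and signature $\sigma$ of the reduction satisfy $r-|\sigma|\geq6$. Theorem~\ref{main} lowers the bound to $2$, which settles the problem left open by their work; see also \cite{FHMT07}. It has the following consequence for 4-manifolds.

\begin{maincorollary}\label{splitting}
  A closed 4-manifold with fundamental group $\ZZ$ and indefinite intersection form is homeomorphic to $Y\#(S^1\times S^3)$ for some simply connected $Y$.
\end{maincorollary}

The topological unknotting conjecture asserts that every $\ZZ$-surface in $S^4$ is unknotted. Freedman and Quinn \cite[Theorem 11.7A]{FQ90} proved it in genus $0$, and Conway and Powell \cite[Theorem 1.1]{CP23} in genus at least $3$. Theorem~\ref{main} supplies genus $1$ and $2$, and applies to any $X$.

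\begin{maintheorem}\label{unknotting}
  Let $X$ be a closed simply connected 4-manifold. Every $\ZZ$-surface of positive genus in $X$ is unknotted. So is every $\ZZ$-sphere, provided that $X$ is indefinite or $b_2(X)\leq1$. In particular, every $\ZZ$-surface in $S^4$ is unknotted.
\end{maintheorem}

Hambleton and Teichner also found a definite form of rank $4$ that is not extended. We show that such forms exist over every definite lattice of rank at least $2$, so the hypotheses above cannot be weakened.

\begin{maintheorem}\label{definite}
  Let $Q$ be a definite unimodular form over $\ZZ$ of rank at least $2$. There are infinitely many isometry classes of nonsingular hermitian forms over $\Lambda$ with reduction $Q$. Every closed simply connected 4-manifold with intersection form $Q$ contains infinitely many inequivalent $\ZZ$-spheres.
\end{maintheorem}

The proof of Theorem~\ref{main} has a parallel in Banerjee and Huxford's work on congruence subgroups of braid groups \cite{BH24}. In their setting only some transvections are available, but a suitable \emph{power} of every transvection is, and these powers generate a whole congruence subgroup. We are in a similar position. An unknown form $M$ has no visible hyperbolic plane. It acquires one over $\QQ$, however, and every rational transvection has a power that preserves $M$. Once a prime $p$ is inverted, the resulting isometries approximate a normal subgroup of the $p$-adic unitary group. As in \cite[Section 6]{BH24}, we then conjugate by transvections to move what remains into a smaller space, here a plane.

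The plane needs its own argument. There we use the case $n=3$, $m=4$ of the main theorem of \cite{BH24}, which is classical \cite{Mil02}: the level $4$ subgroup of $\SL_2(\ZZ)$ is generated by fourth powers of transvections.

\subsection*{Related work}

The bounds in \cite{HT97} and \cite{CP23} come from cancellation theorems that require three hyperbolic planes. Unknotting results for surfaces in manifolds with $b_2-|\sigma|\geq6$ appear in \cite{Sun15,CP23}, and Juh\'asz and Powell \cite{JP24} showed that certain families of tori in $S^4$ are unknotted. Further non-extended definite forms are studied in \cite{FHMT07}.

Hillman and Kawauchi \cite{HK95} asserted the unknotting conjecture in all genera. Their argument rests on the splitting theorem of \cite{Kaw94}, to which the Hambleton--Teichner form is a counterexample. Kawauchi later proposed a geometric repair \cite{Kaw13}, which includes the statement of Corollary~\ref{splitting}. The subsequent papers \cite{CP23,JP24} treat genus $1$ and $2$ as open, and we make no use of \cite{HK95,Kaw94,Kaw13}.

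Our passage from local to global follows the pattern of strong approximation for indefinite quadratic forms, due to Eichler and Kneser \cite{Eic52,Kne56}. For polynomial rings with trivial involution, extension theorems for isotropic forms were proved by Parimala \cite{Par82}, among others. Hermitian matrices over Laurent polynomials with field coefficients were studied by Djokovi\'c \cite{Djo76}. The proof of Proposition~\ref{padic} is a $p$-adic Wiener--Hopf factorization. Lemma~\ref{generators} is a version, allowing isotropic vectors, of the factorization of paraunitary matrices into factors of degree one \cite{Vai93}. The change of lattice in Proposition~\ref{surface-form} is the one used for Seifert matrices in \cite{Ko89,BF15}, and the forms in Theorem~\ref{definite} are modelled on Kneser's neighboring lattices.

\begin{remark}
  An orientation-preserving homeomorphism of $S^4$ is isotopic to the identity, so for $X=S^4$ Theorem~\ref{unknotting} gives a topological ambient isotopy. We say nothing about the smooth unknotting conjecture.
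\end{remark}

\subsection*{Outline of the paper}

Sections~\ref{topology} and~\ref{background} collect the topological and algebraic background. Section~\ref{definite-section} proves Theorem~\ref{definite}, and Section~\ref{rank-two-section} proves Theorem~\ref{main} in rank two. In Section~\ref{reduction} we deduce the remaining results from the rank two case and Theorem~\ref{transvection-theorem}, a statement about $p$-adic unitary groups. That theorem is proved in Section~\ref{final-proof} using powers of transvections.

\section{Surfaces and 4-manifolds as hermitian forms}\label{topology}

Let $Y$ be a compact 4-manifold with an identification $\pi_1(Y)\cong\ZZ$. We write $\lambda_Y$ for the equivariant intersection form on $H_2(Y;\Lambda)$, and $Q_Y$ for the ordinary intersection form. All the topology we need, beyond Freedman's classification of simply connected 4-manifolds, is contained in the next two propositions.

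\begin{proposition}[{\cite[Theorem 10.7A]{FQ90}, \cite{SW00}}]\label{FQ}
  Consider closed 4-manifolds $Y$ with $\pi_1(Y)\cong\ZZ$.
  \begin{enumerate}[label=(\alph*)]
  \item The form $\lambda_Y$ is a nonsingular hermitian form with reduction $Q_Y$.
  \item The form $\lambda_Y$ and the Kirby--Siebenmann invariant determine $Y$ up to homeomorphism.
  \item Every nonsingular hermitian form occurs. If its reduction is odd, it occurs with either Kirby--Siebenmann invariant. If its reduction is even, the invariant is $\sigma/8\bmod2$.
  \end{enumerate}
\end{proposition}

For a $\ZZ$-surface $\Sigma\subset X$, let $\lambda_\Sigma$ be the equivariant intersection form of its exterior.

\begin{proposition}[{Conway--Powell \cite{CP23}}]\label{CP}
  Let $\Sigma$ be a $\ZZ$-surface of genus $g$ in a closed simply connected 4-manifold $X$.
  \begin{enumerate}[label=(\alph*)]
  \item The form $\lambda_\Sigma$ is defined on a free module, and its reduction is the sum of $Q_X$ and a zero form of rank $2g$. Its Gram matrix presents the module $H_1(\Sigma\times S^1;\Lambda)\cong(\Lambda/(t-1))^{2g}$.
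  \item If $\Sigma'\subset X$ is a $\ZZ$-surface of genus $g$ with $\lambda_{\Sigma'}\cong\lambda_\Sigma$, then $\Sigma'$ is equivalent to $\Sigma$.
  \end{enumerate}
\end{proposition}

Part (b) is \cite[Theorem 1.4]{CP23}; it has no restriction on the genus.

\section{Background on hermitian forms}\label{background}

In this section we show that nonsingular forms become extended over $\QQ$ and over each $\ZZ_p$. We write $B^*$ for the conjugate transpose of a matrix, and $\langle x,y\rangle=y^*hx$ for the form with Gram matrix $h$. A vector $v$ is \emph{isotropic} if $\langle v,v\rangle=0$, and \emph{unimodular} if its coordinates generate the unit ideal. We will also use the fact that finitely generated projective modules over $\ZZ[x]$ and over $\Lambda$ are free \cite{Ses58,Swa78}.

\begin{lemma}\label{split-plane}
  If a nonsingular hermitian form over $A\LL$ has a unimodular isotropic vector, then it has an extended orthogonal summand of rank two.
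\end{lemma}

\begin{proof}
  Let $v$ be the vector and choose $w$ with $\langle v,w\rangle=1$. Write $\langle w,w\rangle=c+\mu+\bar\mu$ with $c\in A$. The Gram matrix of $v$ and $w-\mu v$ is $\begin{psmallmatrix}0&1\\1&c\end{psmallmatrix}$, which is constant and invertible.
\end{proof}

\begin{proposition}\label{field}
  If $k$ is a field, every nonsingular hermitian form over $k\LL$ is extended.
\end{proposition}

\begin{proof}
  Let $h$ be a Gram matrix, of size $n$. By the Birkhoff--Grothendieck theorem \cite{HM82},
  \[
    h=h_-\operatorname{diag}(t^{a_1},\ldots,t^{a_n})\,h_+,\qquad h_\pm\in\GL_n(k[t^{\pm}]),
  \]
  where $k[t^+]=k[t]$ and $k[t^-]=k[t^{-1}]$. The unit $\det h$ is fixed by the involution, so it is constant and $\sum a_i=0$.

  If every $a_i$ is zero, then $(h_+^*)^{-1}hh_+^{-1}=(h_+^*)^{-1}h_-$ is hermitian with entries in $k[t^{-1}]$, hence constant. Otherwise some $a_i$ is negative. Let $v$ be the $i$th column of $h_+^{-1}$, which is unimodular. Then $v^*hv$ lies in $t^{-1}k[t^{-1}]$ and is fixed by the involution, so it vanishes. Now apply Lemma~\ref{split-plane} and induct on $n$.
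\end{proof}

\begin{proposition}\label{padic}
  If $p$ is a prime, every nonsingular hermitian form over $\ZZ_p\LL$ is extended.
\end{proposition}

\begin{proof}
  The group $\GL_n(\FF_p\LL)$ is generated by elementary and diagonal matrices, and these lift to $\GL_n(\ZZ_p\LL)$. By Proposition~\ref{field} we may therefore choose a Gram matrix $h$ that is congruent modulo $p$ to $c\coloneqq h(1)$. Write $c^{-1}h=1+pZ$.

  Let $\pi$ be the operator on Laurent series that keeps only the terms of positive degree. The map $B\mapsto1-p\,\pi(ZB)$ is a $p$-adic contraction of $\Mat_n(\ZZ_p[[t]])$. Its fixed point $B$ satisfies $B\equiv1\pmod p$ and
  \[
    \pi(c^{-1}hB)=\pi(B)+p\,\pi(ZB)=0.
  \]
  So $hB$ has entries in $\ZZ_p[t^{-1}]$. Consequently $B=h^{-1}(hB)$ has only finitely many terms, and has entries in $\ZZ_p[t]$. Thus $B^*hB$ is hermitian with entries in $\ZZ_p[t^{-1}]$, hence constant. It is congruent to $c$ modulo $p$, so it is invertible. Taking determinants shows that $B\in\GL_n(\ZZ_p\LL)$.
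\end{proof}

Now let $V$ be a nondegenerate quadratic space over a field $k$ of characteristic zero. We write $\U(V)$ for the isometry group of $V\LL$. It contains $\Orth(V)$ and the following elements.

\begin{definition}[\textbf{Shifts and transvections}]
  For a nondegenerate subspace $W\subseteq V$, the \emph{shift} $r_W$ is multiplication by $t$ on $W\LL$ and the identity on $W^\perp\LL$. Let $e\in V$ be nonzero and isotropic. For $\mu\in k\LL$ with $\bar\mu=-\mu$, and for $z\in V$ orthogonal to $e$, the \emph{transvection} $T_{e,\mu}$ and the \emph{Eichler transvection} $E_{e,z}$ are given by
  \begin{align*}
    T_{e,\mu}(x)&\coloneqq x+\mu\langle x,e\rangle e,\\
    E_{e,z}(x)&\coloneqq x+\langle x,e\rangle z-\langle x,z\rangle e-\tfrac12\langle z,z\rangle\langle x,e\rangle e.
  \end{align*}
\end{definition}

One has $E_{e,z}E_{e,z'}=E_{e,z+z'}$. In particular $E_{e,z}^m=E_{e,mz}$.

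\section{Definite forms in every rank}\label{definite-section}

The reason for Theorem~\ref{definite} is that a vector of bounded norm in a definite extended form has a bounded number of nonzero coefficients.

\begin{proof}[Proof of Theorem~\ref{definite}]
  We may assume $Q$ is positive definite. There is a primitive $e\in Q$ with $\langle e,e\rangle=25m$ for some $m\in\ZZ$. In rank two $Q$ is the standard lattice and we take $e=(3,4)$. In higher rank $Q$ is isotropic modulo $5$ and we use Hensel's lemma. Choose $f\in Q$ with $\langle e,f\rangle=1$, and put $e'=e-25mf$, so that $\langle e,e'\rangle=0$.

  For $\phi\in\Lambda$ with $\bar\phi=-\phi$, define
  \[
    A_\phi(x)\coloneqq x+\tfrac15\phi\langle x,e'\rangle e,\qquad M_\phi\coloneqq A_\phi(Q\LL)\subset\tfrac15Q\LL.
  \]
  We compute
  \[
    \langle A_\phi x,A_\phi y\rangle=\langle x,y\rangle+\tfrac15\phi\bigl(\langle x,e'\rangle\langle e,y\rangle-\langle x,e\rangle\langle e',y\rangle\bigr)-m\phi^2\langle x,e'\rangle\langle e',y\rangle.
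  \]
  This lies in $\Lambda$ because $e'\equiv e\pmod5$. Since $\det A_\phi=1$ and $\phi(1)=0$, the form $M_\phi$ is nonsingular with reduction $Q$.

  Suppose the $M_\phi$ fall into finitely many isometry classes. Then there is a positive integer $C$ such that each $M_\phi$ has a basis $A_\phi x_1,\ldots,A_\phi x_n$ whose norms have constant terms at most $C$. Since $\langle f,e'\rangle\equiv1\pmod5$, some $\mu\coloneqq\langle x_i,e'\rangle$ is nonzero modulo $5$. Write
  \[
    v\coloneqq5A_\phi x_i=5x_i+\phi\mu e=\textstyle\sum_jv_jt^j,\qquad v_j\in Q.
  \]
  The constant term of $\langle v,v\rangle$ is $\sum\langle v_j,v_j\rangle$, so at most $K\coloneqq25C$ of the $v_j$ are nonzero. Now $\langle v,e'\rangle=5\mu$ and $\langle v,f\rangle\equiv\phi\mu\pmod5$. Hence, in $\FF_5\LL$, both $\mu$ and $\phi\mu$ have at most $K$ terms.

  Apply this to the $5^D$ polynomials $\phi=\sum_{j=1}^D\phi_j(t^j-t^{-j})$ with $0\leq\phi_j\leq4$, and work modulo $5$. After multiplying $\mu$ by a power of $t$, we have $\mu\in\FF_5[t]$ and $\mu(0)\neq0$. The polynomial $t^D\phi$ has degree at most $2D$, so it is determined by $\mu$ and $t^D\phi\mu$ modulo $t^{2D+1}$. This gives $5^D\leq(10D+5)^{2K}$, which is false for large $D$. The first assertion follows.

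  Now let $X$ be simply connected with intersection form $Q$. By Proposition~\ref{FQ}, each $M_\phi$ is the form of a closed manifold $Y$ with the same Kirby--Siebenmann invariant as $X$. Surgery on a generator of $\pi_1(Y)$ gives a simply connected manifold with the same intersection form and Kirby--Siebenmann invariant as $X$, hence gives $X$ \cite[Theorem 10.1]{FQ90}. The belt sphere $\Sigma$ of the surgery has exterior $Y\smallsetminus(S^1\times\mathring D^3)$, so it is a $\ZZ$-sphere with $\lambda_\Sigma\cong M_\phi$. Equivalent spheres have isometric forms, up to the substitution $t\mapsto t^{-1}$. So infinitely many of these spheres are inequivalent.
\end{proof}

\section{Rank two from level 4 and fourth powers}\label{rank-two-section}

In this section we prove the first case of Theorem~\ref{main}, to which the others will be reduced.

\begin{theorem}\label{rank-two}
  Every nonsingular indefinite hermitian form of rank two over $\Lambda$ is extended.
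\end{theorem}

Let $x=t+t^{-1}$. The subring of $\Lambda$ fixed by the involution is $R\coloneqq\ZZ[x]$, and $\Lambda=R\oplus Rt$. The points $t=\pm1$ lie over $x=\pm2$, and these agree modulo $4$. This is why level $4$ appears.

\subsection{An interpolation lemma}

\begin{lemma}\label{interpolation}
  Let $\xi_+,\xi_-\in\ZZ^2$ be primitive with $\xi_+\equiv\xi_-\pmod4$. There is a unimodular $\xi\in R^2$ that takes the value $\xi_\pm$ at $x=\pm2$.
\end{lemma}

\begin{proof}
  Choose $A_\pm\in\SL_2(\ZZ)$ with first column $\xi_\pm$. Modulo $4$, the matrix $A_-^{-1}A_+$ equals $\begin{psmallmatrix}1&j\\0&1\end{psmallmatrix}$ for some $j\in\ZZ$. Then $\gamma\coloneqq A_-\begin{psmallmatrix}1&j\\0&1\end{psmallmatrix}A_+^{-1}$ is the identity modulo $4$ and takes $\xi_+$ to $\xi_-$.

  The kernel of $\SL_2(\ZZ)\to\SL_2(\ZZ/4\ZZ)$ is the normal closure of $\begin{psmallmatrix}1&4\\0&1\end{psmallmatrix}$ \cite{Mil02,BH24}. So $\gamma=\prod_i(1+4N_i)$ for some integer matrices $N_i$ with $N_i^2=0$. Take
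  \[
    \xi\coloneqq\Bigl(\prod_i\bigl(1+(2-x)N_i\bigr)\Bigr)\xi_+.
  \]
  The product lies in $\SL_2(R)$, equals $1$ at $x=2$, and equals $\gamma$ at $x=-2$.
\end{proof}

\subsection{Proof of the rank two case}

\begin{proof}[Proof of Theorem~\ref{rank-two}]
  Let $M=\Lambda^2$ have Gram matrix $\begin{psmallmatrix}a&b\\\bar b&d\end{psmallmatrix}$. Its determinant is a unit fixed by the involution and is negative at $t=1$, so $ad-b\bar b=-1$. By Lemma~\ref{split-plane} it is enough to find a unimodular isotropic vector. Put
  \[
    \theta(v)\coloneqq\Theta\bar v,\qquad\Theta\coloneqq\begin{pmatrix}-b&-d\\a&\bar b\end{pmatrix}.
  \]
  Then $\Theta\bar\Theta=1$, so $\theta$ is an antilinear involution. Moreover $\langle v,v\rangle=\det(v,\theta v)$, so $v$ is isotropic if and only if $v$ and $\theta v$ are linearly dependent.

  The lattice $M(1)$ is indefinite and unimodular of rank two, so it has a primitive isotropic vector. By Proposition~\ref{padic}, $M\otimes\ZZ_2$ then has a unimodular isotropic vector $v_0$. We have $\theta v_0=\eta v_0$ for some $\eta\in\ZZ_2\LL$ with $\eta\bar\eta=1$, which forces $\eta=\pm t^j$. Replace $\theta$ and $\Theta$ by $\eta^{-1}\theta$ and $\eta^{-1}\Theta$. Now $\theta$ is an antilinear involution of $M$ that fixes $v_0$, and all of its fixed vectors are isotropic.

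  Let $F\subset M$ be the $R$-module of fixed vectors. It is the kernel of the endomorphism $\theta-1$ of the free $R$-module $M$. Since $R$ has global dimension two, $F$ is projective, and hence free. It has rank two by Galois descent over the fraction fields. Let $B\in\Mat_2(\Lambda)$ have a basis of $F$ as its columns. For any $v\in M$,
  \[
    (t-t^{-1})v=\bigl(tv+\theta(tv)\bigr)-t^{-1}(v+\theta v)\in\Lambda F.
  \]
  Therefore $B$ becomes invertible once $t-t^{-1}$ is inverted.

  Next we examine $B$ at $t=\pm1$. The integer matrix $\Theta(\pm1)$ is an involution of determinant $-1$, so its fixed lattice is spanned by one primitive vector $w_\pm$. Evaluation at $t=\pm1$ maps $F$ into $\ZZ w_\pm$. The image contains $2w_\pm$, the value of $w_\pm+\theta w_\pm$. It also contains an odd multiple of $w_\pm$, because $v_0\in F\otimes\ZZ_2$ is unimodular. So the image is all of $\ZZ w_\pm$, and
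  \[
    B(\pm1)=w_\pm\ell_\pm
  \]
  for primitive integer row vectors $\ell_\pm$. As $B(1)\equiv B(-1)\pmod2$, we have $\ell_+\equiv\ell_-\pmod2$.

  Choose $\xi_+\in\ZZ^2$ with $\ell_+\xi_+=1$. Then $\ell_-\xi_+$ is odd. Changing the signs of $w_-$ and $\ell_-$ if necessary, we may assume it is $1$ modulo $4$. Since $\ell_-$ is primitive, there is then $\xi_-\equiv\xi_+\pmod4$ with $\ell_-\xi_-=1$. Let $\xi\in R^2$ be given by Lemma~\ref{interpolation}, and put $v\coloneqq B\xi$.

  The vector $v$ lies in $F$, so it is isotropic. Let $\mathfrak m$ be a maximal ideal of $\Lambda$. If $t-t^{-1}\notin\mathfrak m$, then $B$ is invertible modulo $\mathfrak m$, and $v\not\equiv0$ because $\xi$ is unimodular. Otherwise $t\equiv\pm1$ modulo $\mathfrak m$, and $v\equiv w_\pm\ell_\pm\xi_\pm=w_\pm\not\equiv0$. Hence $v$ is unimodular.
\end{proof}

\section{Reduction of the main theorems to a result on transvections}\label{reduction}

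Let $V=V_0\perp H$ be a nondegenerate quadratic space over $\QQ$, where $H$ is a hyperbolic plane. A \emph{lattice} is the $\Lambda$-span $M$ of a $\QQ\LL$-basis of $V\LL$. For a prime $p$ we write $M_p\coloneqq M\otimes_\ZZ\ZZ_p$, regarded as a subset of $(V\otimes\QQ_p)\LL$. A vector of $V\LL$ lies in $M$ if and only if it lies in every $M_p$. We set
\[
  G\coloneqq\U(V),\qquad G_p\coloneqq\U(V\otimes\QQ_p),\qquad U_p\coloneqq\U(H\otimes\QQ_p)\leq G_p,
\]
where $U_p$ acts trivially on $V_0$.

\begin{theorem}\label{transvection-theorem}
  Let $M$ be a lattice and $p$ a prime. Let $K\leq G_p$ be the stabilizer of $M_p$, and let $\Gamma\leq G$ be the stabilizer of $M[1/p]$. Then
  \[
    G_p=K\,\Gamma\,U_p.
  \]
\end{theorem}

The proof, which constructs the required elements of $\Gamma$ from powers of transvections, is given in Section~\ref{final-proof}.

\subsection{Proof of Theorem~\ref{main} from Theorem~\ref{transvection-theorem}}

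\begin{proof}
  Let $M$ be nonsingular and indefinite, and let $Q=M(1)$. By the classification of indefinite unimodular lattices \cite[Chapter V]{Ser73}, we have $Q=Q_0\perp Q_1$ with $Q_1$ indefinite of rank two. Put $V_0=Q_0\otimes\QQ$ and $H=Q_1\otimes\QQ$, which is a hyperbolic plane. By Proposition~\ref{field}, we may regard $M$ as a lattice in $V\LL$. Let $L\coloneqq Q\LL$ be the standard lattice.

  Call a prime $p$ \emph{good} if $M_p=uL_p$ for some $u\in U_p$. All but finitely many primes satisfy $M_p=L_p$ and so are good. Suppose $p$ is not good. By Proposition~\ref{padic}, the forms $M_p$ and $L_p$ are isometric, so $M_p=\sigma L_p$ for some $\sigma\in G_p$. Write $\sigma=\kappa\gamma u$ as in Theorem~\ref{transvection-theorem}. Then
  \[
    (\gamma^{-1}M)_p=\gamma^{-1}\kappa^{-1}M_p=uL_p.
  \]
  For $\ell\neq p$ we have $(\gamma^{-1}M)_\ell=M_\ell$, since $\gamma$ preserves $M[1/p]$. So replacing $M$ by the isometric lattice $\gamma^{-1}M$ makes $p$ good and affects no other prime. After finitely many such steps every prime is good.

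  Now the orthogonal projection onto $V_0\LL$ preserves each $M_p$, with image $(Q_0\otimes\ZZ_p)\LL$. It therefore preserves $M$, with image $Q_0\LL$. Thus
  \[
    M=Q_0\LL\perp M',\qquad M'\subset H\LL.
  \]
  The summand $M'$ is projective, hence free, and it is nonsingular and indefinite of rank two. By Theorem~\ref{rank-two} it is extended, and so is $M$.
\end{proof}

\subsection{Proof of Corollary~\ref{splitting} from Theorem~\ref{main}}

\begin{proof}
  Let $X$ be the manifold. There is a closed simply connected $Y$ with the same intersection form and Kirby--Siebenmann invariant as $X$ \cite[Theorem 10.1]{FQ90}; in the even case both invariants equal $\sigma/8$. By Theorem~\ref{main}, the manifolds $X$ and $Y\#(S^1\times S^3)$ both have equivariant form $Q_X\LL$. They are homeomorphic by Proposition~\ref{FQ}.
\end{proof}

\subsection{Proof of Theorem~\ref{unknotting} from Theorem~\ref{main}}

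The form of a surface of positive genus is singular, but it embeds in a nonsingular one. Put $s\coloneqq t-1$.

\begin{proposition}\label{surface-form}
  Let $Q$ be a unimodular form over $\ZZ$ of rank $b$. Let $L$ be a hermitian form over $\Lambda$ whose reduction is the sum of $Q$ and a zero form of rank $2g$, and whose determinant is a unit times $s^{2g}$. If $g\geq1$, or $Q$ is indefinite, or $b\leq1$, then
  \[
    L\cong Q\LL\perp\begin{pmatrix}0&s\\\bar s&0\end{pmatrix}^{\perp g}.
  \]
\end{proposition}

\begin{proof}
  Choose a basis $x_1,\ldots,x_b,y_1,\ldots,y_{2g}$ of $L$ whose Gram matrix at $t=1$ is $Q\oplus0$. Then $\langle y_i,L\rangle\subseteq s\Lambda$. Let $\omega_{ij}$ be the value of $\langle y_i,y_j\rangle/s$ at $t=1$. The matrix $\omega$ is skew-symmetric, since $\bar s=-t^{-1}s$.

  Dividing the entries $\langle y_i,-\rangle$ of the Gram matrix by $s$ gives an invertible matrix. At $t=1$ this matrix is block triangular with diagonal blocks $Q$ and $\omega$, so $\omega$ is unimodular. After an integral change of basis, the $y_i$ form a symplectic basis $u_1,v_1,\ldots,u_g,v_g$ for $\omega$. In particular $\langle u_i,u_j\rangle\in s^2\Lambda$.

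  Let $M\supseteq L$ be the free module with basis $x_i$, $u_j/s$, $v_j$. The pairing on $M$ takes values in $\Lambda$ and its determinant is a unit. We have $sM\subseteq L$. In $M(1)$, the images of the $x_i$ span a copy of $Q$. The images $e_j$ of the $v_j$ span a totally isotropic direct summand of $Q^\perp$ of half the rank. Hence $Q^\perp$ has a basis $e_1,f_1,\ldots,e_g,f_g$ with $\langle e_i,f_j\rangle=\delta_{ij}$. Put $c_{ij}=\langle f_i,f_j\rangle\in\ZZ$.

  By hypothesis $M$ is indefinite or has rank at most one. It is extended, by Theorem~\ref{main} in the first case and trivially in the second. Identify $M$ with $M(1)\LL$ by an isometry that induces the identity on reductions. Then $L$ is the preimage of $Q\oplus\bigoplus\ZZ e_j$, so it is spanned by $Q$, the $e_j$, and the vectors
  \[
    f_i'\coloneqq sf_i+\textstyle\sum_kc_{ik}e_k.
  \]
  Finally $\langle f_i',e_j\rangle=s\delta_{ij}$ and $\langle f_i',f_j'\rangle=(s\bar s+s+\bar s)c_{ij}=0$.
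\end{proof}

\begin{proof}[Proof of Theorem~\ref{unknotting}]
  By Propositions~\ref{CP}(a) and~\ref{surface-form}, under the stated hypotheses all $\ZZ$-surfaces of genus $g$ in $X$ have isometric forms. They are all equivalent by Proposition~\ref{CP}(b), and the unknotted surface is one of them.
\end{proof}

\section{Proof of the result on transvections}\label{final-proof}

We now prove Theorem~\ref{transvection-theorem}. Fix a basis $e,f$ of $H$ consisting of isotropic vectors with $\langle e,f\rangle=1$. Let $N$ be the normal closure in $G_p$ of the Eichler transvections
\[
  E_{e,z},\quad E_{f,z}\qquad(z\in V_0\otimes\QQ_p).
\]
We will show that $N\subseteq K\Gamma$ and that $G_p=NU_p$. Together these give the theorem.

\subsection{Step one: generators for the unitary group}

\begin{lemma}\label{generators}
  Let $W$ be a nondegenerate quadratic space over a field $k$ of characteristic zero. Then $\U(W)$ is generated by the reflections in anisotropic vectors $u\in W$, the shifts $r_{ku}$ along such vectors, and the transvections $T_{e',\mu}$ with $e'\in W$ isotropic.
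\end{lemma}

\begin{proof}
  Let $G'$ be the subgroup these elements generate. It contains $\Orth(W)$ by the Cartan--Dieudonn\'e theorem. Using orthogonal bases, it also contains every shift, including multiplication by $t$.

  We claim that any $x\in W\LL$ with $\langle x,x\rangle\in k^\times$ can be moved into $W$ by $G'$. Multiplying by a power of $t$, write $x=x_0+\cdots+x_dt^d$ with $x_0,x_d\neq0$. It is enough to show that $d$ can be decreased if $d\geq1$. The coefficient of $t^d$ in $\langle x,x\rangle$ is $\langle x_d,x_0\rangle$, so this vanishes.

  Suppose first that $x_0$ and $x_d$ are linearly independent. If $x_d$ is anisotropic, let $P=kx_d$. Otherwise choose $w$ with $\langle w,x_d\rangle=1$ and $\langle w,x_0\rangle=0$, and let $P=kx_d+kw$. Either way $P$ is nondegenerate, $x_d\in P$, and $x_0\in P^\perp$. Hence all terms of $r_P^{-1}x$ have degrees in $[0,d-1]$.

  Suppose instead that $x_d$ is a multiple of $e'\coloneqq x_0$, which is then isotropic. Choose an isotropic $f'\in W$ with $\langle e',f'\rangle=1$, let $P$ be the orthogonal complement of $e'$ and $f'$, and write
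  \[
    x=ae'+y+bf',\qquad a,b\in k[t],\quad y\in P[t].
  \]
  The coefficients $a_0$ and $a_d$ are nonzero, and all terms of $y$ and $b$ have degrees in $[1,d-1]$.

  If $y\neq0$, apply $r_P^{\,d-\deg y}$. This preserves $d$ and $x_0$, and makes $x_d$ independent of $x_0$, so we are in the first case.

  If $y=0$, then $a\bar b+b\bar a\in k^\times$, so $b\neq0$. Let $i$ and $j$ be the lowest and highest degrees of the terms of $b$. The top terms of $a\bar b$ and $b\bar a$ are $a_db_it^{d-i}$ and $a_0b_jt^j$. Both have positive degree, so they cancel, and $i+j=d$. Put $\mu=-(a_d/b_j)(t^i-t^{-i})$. Then $T_{e',\mu}$ replaces $a$ by $a+\mu b$, whose terms have degrees in $[0,d-1]$. This proves the claim.

  Now let $\sigma\in\U(W)$ and let $u\in W$ be anisotropic. By the claim and Witt's theorem, we may multiply $\sigma$ by an element of $G'$ so that it fixes $u$. It then lies in $\U(u^\perp)$, and the lemma follows by induction on $\dim W$.
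\end{proof}

\subsection{Step two: $G$ is dense in $G_p$}

Fix a basis of $V$. Give a matrix over $\QQ_p\LL$ the norm equal to the largest $p$-adic absolute value of a coefficient of one of its entries. This norm is submultiplicative, and inversion in $G_p$ is given by taking adjoints. So $G_p$ is a topological group. If $\sigma\in G_p$ is close to $1$, then $\sigma$ and $\sigma^{-1}$ have entries in $\ZZ_p\LL$ with respect to a basis of $M$. Hence $K$ is open.

The closure of $G$ is a subgroup of $G_p$, and we check that it contains the generators from Lemma~\ref{generators}. The reflection in $u$ and the shift along $u$ depend continuously on the anisotropic vector $u$, and $V$ is dense in $V\otimes\QQ_p$. So the closure contains these elements, and hence contains $\Orth(V\otimes\QQ_p)$. By Witt's theorem, any $T_{e',\mu}$ is conjugate under $\Orth(V\otimes\QQ_p)$ to $T_{e,\mu}$. The latter is a limit of transvections $T_{e,\mu'}$ in which $\mu'$ has rational coefficients. Thus $G$ is dense.

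\subsection{Step three: powers of transvections give $N\subseteq K\Gamma$}

Let $\overline\Gamma$ be the closure of $\Gamma$ in $G_p$. Take $\sigma\in G$ and $z\in V_0$. There are endomorphisms $Z_1,Z_2$ of $V\LL$ such that
\[
  \sigma E_{e,cz}\sigma^{-1}=1+cZ_1+c^2Z_2\qquad\text{for all }c\in\QQ_p.
\]
Choose $m\geq1$ such that $mZ_1$ and $m^2Z_2$ map $M$ into itself. Then the $m$th power of $\sigma E_{e,z}\sigma^{-1}$ preserves $M$. More generally, $\sigma E_{e,cz}\sigma^{-1}\in\Gamma$ for every $c\in m\ZZ[1/p]$.

The subgroup $m\ZZ[1/p]$ is dense in $\QQ_p$, whatever the value of $m$. So $\sigma E_{e,cz}\sigma^{-1}\in\overline\Gamma$ for every $c\in\QQ_p$. Since $E_{e,z}$ is additive in $z$, we conclude that
\[
  \sigma E_{e,z}\sigma^{-1}\in\overline\Gamma\qquad\text{for all }\sigma\in G,\ z\in V_0\otimes\QQ_p.
\]
By step two the same holds for all $\sigma\in G_p$. The argument applies equally with $f$ in place of $e$, so $N\leq\overline\Gamma$. As $K$ is open, $\overline\Gamma\subseteq K\Gamma$.

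\subsection{Step four: conjugate the generators into the plane}

Since $N$ is normal, $NU_p$ is a subgroup of $G_p$. We show that it contains the generators from Lemma~\ref{generators}.

Let $u=ae+y+bf$ be an anisotropic vector of $V\otimes\QQ_p$, where $y\in V_0\otimes\QQ_p$. If $b\neq0$, then $E_{e,-y/b}$ moves $u$ into $H\otimes\QQ_p$. If $a\neq0$, then $E_{f,-y/a}$ does so. If $a=b=0$, we first apply $E_{e,z}$ for some $z$ with $\langle y,z\rangle\neq0$, which makes $a$ nonzero.

Consequently the reflection in $u$ and the shift along $u$ are conjugate under $N$ to elements of $U_p$, and so they lie in $NU_p$. In particular $NU_p$ contains $\Orth(V\otimes\QQ_p)$. Each $T_{e',\mu}$ is conjugate under this group to $T_{e,\mu}\in U_p$, so it too lies in $NU_p$.

Therefore $G_p=NU_p\subseteq K\Gamma U_p$, which proves Theorem~\ref{transvection-theorem}.\qed

\begin{thebibliography}{FHMT07}

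\bibitem[BF15]{BF15} M. Borodzik and S. Friedl, \emph{The unknotting number and classical invariants, I}, Algebr. Geom. Topol. 15 (2015), 85--135.

\bibitem[BH24]{BH24} I. Banerjee and P. Huxford, \emph{Generators for the level $m$ congruence subgroups of braid groups}, arXiv:2409.09612.

\bibitem[CP23]{CP23} A. Conway and M. Powell, \emph{Embedded surfaces with infinite cyclic knot group}, Geom. Topol. 27 (2023), 739--821.

\bibitem[Djo76]{Djo76} D. \v Z. Djokovi\'c, \emph{Hermitian matrices over polynomial rings}, J. Algebra 43 (1976), 359--374.

\bibitem[Eic52]{Eic52} M. Eichler, \emph{Quadratische Formen und orthogonale Gruppen}, Springer, 1952.

\bibitem[FHMT07]{FHMT07} S. Friedl, I. Hambleton, P. Melvin and P. Teichner, \emph{Non-smoothable four-manifolds with infinite cyclic fundamental group}, Int. Math. Res. Not. (2007).

\bibitem[FQ90]{FQ90} M. H. Freedman and F. Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.

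\bibitem[HK95]{HK95} J. A. Hillman and A. Kawauchi, \emph{Unknotting orientable surfaces in the 4-sphere}, J. Knot Theory Ramifications 4 (1995), 213--224.

\bibitem[HM82]{HM82} M. Hazewinkel and C. F. Martin, \emph{A short elementary proof of Grothendieck's theorem on algebraic vectorbundles over the projective line}, J. Pure Appl. Algebra 25 (1982), 207--211.

\bibitem[HT97]{HT97} I. Hambleton and P. Teichner, \emph{A non-extended Hermitian form over $\ZZ[\ZZ]$}, Manuscripta Math. 93 (1997), 435--442.

\bibitem[JP24]{JP24} A. Juh\'asz and M. Powell, \emph{Examples of topologically unknotted tori}, Trans. Amer. Math. Soc. Ser. B 11 (2024).

\bibitem[Kaw94]{Kaw94} A. Kawauchi, \emph{Splitting a 4-manifold with infinite cyclic fundamental group}, Osaka J. Math. 31 (1994), 489--495.

\bibitem[Kaw13]{Kaw13} A. Kawauchi, \emph{Splitting a 4-manifold with infinite cyclic fundamental group, revised}, J. Knot Theory Ramifications 22 (2013).

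\bibitem[Kne56]{Kne56} M. Kneser, \emph{Klassenzahlen indefiniter quadratischer Formen in drei oder mehr Ver\"anderlichen}, Arch. Math. 7 (1956), 323--332.

\bibitem[Ko89]{Ko89} K. H. Ko, \emph{A Seifert-matrix interpretation of Cappell and Shaneson's approach to link cobordisms}, Math. Proc. Cambridge Philos. Soc. 106 (1989), 531--545.

\bibitem[Mil02]{Mil02} G. A. Miller, \emph{Groups defined by the orders of two generators and the order of their product}, Amer. J. Math. 24 (1902), 96--100.

\bibitem[Par82]{Par82} R. Parimala, \emph{Quadratic spaces over polynomial extensions of regular rings of dimension 2}, Math. Ann. 261 (1982), 287--292.

\bibitem[Ser73]{Ser73} J.-P. Serre, \emph{A course in arithmetic}, Springer, 1973.

\bibitem[Ses58]{Ses58} C. S. Seshadri, \emph{Triviality of vector bundles over the affine space $K^2$}, Proc. Nat. Acad. Sci. U.S.A. 44 (1958), 456--458.

\bibitem[Sun15]{Sun15} N. Sunukjian, \emph{Surfaces in 4-manifolds: concordance, isotopy, and surgery}, Int. Math. Res. Not. (2015), 7950--7978.

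\bibitem[SW00]{SW00} R. Stong and Z. Wang, \emph{Self-homeomorphisms of 4-manifolds with fundamental group $\ZZ$}, Topology Appl. 106 (2000), 49--56.

\bibitem[Swa78]{Swa78} R. G. Swan, \emph{Projective modules over Laurent polynomial rings}, Trans. Amer. Math. Soc. 237 (1978), 111--120.

\bibitem[Vai93]{Vai93} P. P. Vaidyanathan, \emph{Multirate systems and filter banks}, Prentice Hall, 1993.

\end{thebibliography}

\end{document}
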